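\documentclass[a4paper,12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}
\begin{document}
\newtheorem{theoremenv}{Theorem}
\newtheorem{propositionenv}[theoremenv]{Proposition}
\newtheorem{lemmaenv}[theoremenv]{Lemma}
\newtheorem{problemenv}[theoremenv]{Problem}
\def\proof{\noindent\textbf{Proof. }}
\def\endproof{\hfill$\Box$}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\begin{center}
\Large On Bohr's problem on sums of sines\\[20pt]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}\noindent Let $A$ be a set of $n$ positive integers. By Parseval's identity the sum $\sum_{a\in A}\sin 2\pi a\theta$ is somewhere as large as $\sqrt{n/2}$. Konyagin improved this by a logarithmic factor, and Bourgain constructed sets for which the sum is uniformly $O(n^{2/3})$. We prove that
\[ \max_\theta\; \sum_{a \in A} \sin 2\pi a\theta \; \geq \; n^{5/9}(\log n)^{-2}\]
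for every $A$, once $n$ is large. Thus square-root cancellation in a sum of sines always fails by a power of $n$.\end{abstract}

\noindent\textbf{1. Introduction.} For a finite set $A$ of positive integers write
\[ S(\theta) \; = \; S_A(\theta) \; = \; \sum_{a\in A}\sin 2\pi a\theta, \]
and define
\[ s(n) \; = \; \inf_{|A|=n}\Vert S_A\Vert_\infty. \]
Since $S$ is odd, $\Vert S\Vert_\infty$ is also its maximum. The corresponding sum of cosines equals $n$ at the origin, but for sines there is no obvious place to look for a large value. Parseval's identity gives $s(n)\geq\sqrt{n/2}$, and the question is how nearly this can be attained.\\[11pt]
The problem goes back to work of Bohr \cite{Bohr} on the uniform convergence of Dirichlet series. Bourgain \cite{BourgainSine} (see also \cite{Kahane}) showed by a random construction that $s(n)\ll n^{2/3}$. Konyagin \cite{Konyagin} showed that the Parseval bound is not of the right order, by proving that
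\[ s(n) \; \gg \; \Big(\frac{n\log n}{\log\log n}\Big)^{1/2}. \]
These are the best bounds known to us. The related problem of Chowla, on negative values of cosine sums, has recently seen polynomial lower bounds \cite{Bedert,JMTZ,Shankar}. Those concern exponents below $1/2$, which for sines come free of charge.\\[11pt]
Konyagin's theorem leaves open the possibility that $1/2$ is still the correct exponent.
\begin{problemenv}[Square-root cancellation for sines]\label{prob} Is $s(n)\ll_\epsilon n^{1/2+\epsilon}$ for every $\epsilon>0$?
\end{problemenv}
We show that it is not.
\begin{theoremenv}\label{mainthm} For all sufficiently large $n$ we have $s(n)\geq n^{5/9}(\log n)^{-2}$.
\end{theoremenv}
This settles Problem \ref{prob}. It does not determine the true exponent, which is now confined to $[5/9,2/3]$.\\[11pt]
Our argument has a feature in common with the method by which Green and Ruzsa \cite{GR} obtained a power loss in the Hardy--Littlewood majorant problem. They multiply together polynomials $p(D^i\theta)$. Each factor reads essentially one digit of $\theta$, so integrals factorise, and a small gain at each digit accumulates to a power. We use a product over separated scales as a test function, in the manner of a Riesz product, with each factor favouring those values of one digit for which the corresponding part of $S$ is positive. As $A$ is given to us, the factors cannot be made independent: each of them also sees the earlier digits. Most of the work lies in showing that the boundedness of $S$ itself keeps this dependence under control.\\[11pt]
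The product is described in \S2 and analysed in \S3. One ingredient, a bound for the additive structure of $A$, is proved in \S4. We write $e(x)=e^{2\pi ix}$ and $L=\log n$. Implied constants are absolute, and $n$ is always sufficiently large.\\[11pt]
\noindent\textbf{2. The product construction.} Let $|A|=n$ and suppose that $\Vert S\Vert_\infty\leq M$. We begin with two counting estimates. The first says that $A$ is spread over many scales, and the second that few of its large elements are close together.
\begin{lemmaenv}\label{count} Let $X,Y>0$.
\begin{enumerate}
\item[(i)] We have $|A\cap[X,2X]|\leq 5M/2$.
\item[(ii)] There are at most $4M^2$ pairs $(a,a')\in A^2$ with $a,a'\geq Y$ and $|a-a'|\leq Y$.
\end{enumerate}
\end{lemmaenv}
\proof If $t$ is exponentially distributed with mean $1/(2\pi X)$, then
\begin{equation}\label{chi} \E\, e(xt) \; = \; \frac{1}{1-ix/X}. \end{equation}
The imaginary part is positive for $x>0$, and is at least $2/5$ on $[X,2X]$. Since $\E S(t)\leq M$, we obtain (i).

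For (ii), give $t$ the Fej\'er distribution with $\E\, e(xt)=\phi(x)=\max(0,1-|x|/2Y)$. Then
\[ M^2 \; \geq \; \E S(t)^2 \; = \; \tfrac12\sum_{a,a'\in A}\big(\phi(a-a')-\phi(a+a')\big). \]
Every term is non-negative, and each pair in question contributes at least $1/4$ to the right-hand side.\endproof\\[11pt]
A set is \emph{dissociated} if its subsets have distinct sums. Let $\dim\Gamma$ be the largest size of a dissociated subset of $\Gamma$. Put $A_i=A\cap[2^i,2^{i+1})$ and
\[ Q_i \; = \; \max_{\emptyset\neq\Gamma\subseteq A_i}\frac{|\Gamma|^2}{\dim\Gamma}, \qquad Q \; = \; \sum_i Q_i, \]
with $Q_i=0$ if $A_i$ is empty. Thus $Q_i$ is large when $A_i$ has a large subset generated by few elements. The following is proved in \S4.
\begin{propositionenv}\label{struct} We have $Q\ll M^2L^4$.
\end{propositionenv}
Until the end of \S3 we suppose, for a contradiction, that $M=n^{5/9}L^{-2}$ is an upper bound for $\Vert S\Vert_\infty$. Set
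\[ \beta=\frac{256M}{n},\qquad N=\lceil 256\beta M^2\rceil,\qquad G=\frac{16M^2}{N},\qquad k=\lfloor n/N\rfloor. \]
Then $\beta M$ and $N/(ML)$ tend to infinity, $\beta$ tends to zero, and
\begin{equation}\label{params} \beta G\leq \tfrac1{16},\qquad kN\geq \tfrac n2,\qquad k\asymp n^2/M^3. \end{equation}

\noindent\emph{The frequencies.} List $A$ in increasing order and cut it into $k$ consecutive pieces, each with at least $N$ elements. Let $Y_j$ be the least element of the $j$th piece, and put $Y_{k+1}=\infty$. A \emph{$j$-cluster} is a maximal run of consecutive elements of $A$ in which all gaps are less than $Y_j$. Its diameter is less than $nY_j$. Let $B_j$ be the union of those $j$-clusters which lie in $[nY_j,Y_{j+1}/n]$ and have at most $G$ elements. We claim that
\begin{equation}\label{size} |B_j| \; \geq \; N/2. \end{equation}
By Lemma \ref{count}(i), all but $O(ML)$ elements of the $j$th piece lie in $[2nY_j,Y_{j+1}/2n]$, and their clusters lie in $[nY_j,Y_{j+1}/n]$. By Lemma \ref{count}(ii) with $Y=nY_j$, the squares of the sizes of these clusters sum to at most $4M^2$. So those of size greater than $G$ contain at most $4M^2/G=N/4$ elements in all, and \eqref{size} follows. In particular $Y_{j+1}\geq n^2Y_j$.

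Let $Q(j)$ be the sum of $Q_i$ over those $i$ for which $A_i$ meets $B_j$. No $A_i$ meets two of the sets $B_j$. Hence at least $k/2$ indices $j$ satisfy
\begin{equation}\label{active} Q(j) \; \leq \; 2Q/k. \end{equation}
Call these indices \emph{active}, and for all other $j$ replace $B_j$ by the empty set.\\[11pt]
\emph{The digits.} It is convenient to use smoothed digits. Let $r=2\lceil 15L\rceil$. Take independent random variables $t_0,\dots,t_k$, where $t_0$ is uniform on $[0,1]$ and $t_j$, for $j\geq1$, has density $\kappa_j^r$ on $\mathbb R$. Here $\kappa_j(x)$ is a constant multiple of $\sin(2\pi Y_jx/r)/x$. The function $\phi_j(y)=\E\,e(yt_j)$ is a multiple of the $r$-fold convolution of the indicator of $[-Y_j/r,Y_j/r]$. It is therefore even, takes values in $[0,1]$, and satisfies
\begin{equation}\label{support} \phi_j(y)=0\qquad\mbox{for }|y|\geq Y_j. \end{equation}
Also $\E t_j^2\ll r^3/Y_j^2$, so that $1-\phi_j(y)\ll r^3y^2/Y_j^2$. Writing $\psi_j=\prod_{l>j}\phi_l$, we deduce that
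\begin{equation}\label{psi} \tfrac12\leq\psi_j(b)\leq1\qquad\mbox{for }b\in B_j. \end{equation}
Put $\theta_j=t_0+\dots+t_j$, which is uniformly distributed modulo $1$. Let $\F_j$ be the $\sigma$-algebra generated by $t_0,\dots,t_j$, and write $\E_j$ for conditional expectation given $\F_j$. Define
\[ S_j \; = \; \E_jS(\theta_k) \; = \; \sum_{a\in A}\psi_j(a)\sin2\pi a\theta_j,\qquad T_j \; = \; \sum_{b\in B_j}\psi_j(b)\sin2\pi b\theta_j. \]
Then $(S_j)$ is a martingale with $|S_j|\leq M$ and $\E S_0=0$. If $b\in B_j$ and $a\in A\setminus B_j$ then $|a\pm b|\geq Y_j$, because $B_j$ is a union of $j$-clusters. Thus \eqref{support} gives the exact identities
\begin{equation}\label{orth} \E_{j-1}T_j=0,\qquad \E_{j-1}(T_jS_j)=\E_{j-1}T_j^2=V_j, \end{equation}
where
\begin{equation}\label{V} V_j \; = \; \tfrac12\sum_{b,b'\in B_j}\psi_j(b)\psi_j(b')\phi_j(b-b')\cos2\pi(b-b')\theta_{j-1}. \end{equation}

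\noindent\emph{The product.} We should like to use $\prod_j(1+\beta T_j)$, but its factors may be negative and must be truncated. Let $\delta=n^{-10}$, let $z_j=\beta T_j1_{\{|\beta T_j|>1/4\}}$, and let $\Omega_j\in\F_{j-1}$ be the event that $\E_{j-1}|z_j|\leq\delta$. Define
\[ f_j \; = \; 1_{\Omega_j}\big(\beta T_j-z_j+\E_{j-1}z_j\big),\qquad \mu_j \; = \; \prod_{l=1}^j(1+f_l),\qquad\mu_0=1. \]
Then $|f_j|\leq1/2$ and $\E_{j-1}f_j=0$. So $\mu_j$ is positive and has mean $1$, and consequently
\begin{equation}\label{upper} \E\big(\mu_kS(\theta_k)\big) \; \leq \; M. \end{equation}
We will show that the left-hand side is at least $2M-o(1)$.\\[11pt]
\noindent\textbf{3. Proof that the product succeeds.} There are three steps. We bound a moment of $\mu_j$, deduce that the truncation is negligible, and then show that the non-zero Fourier coefficients of $\mu_j$ are small.

The first step is an argument of John--Nirenberg type. The product can only grow by pushing $S_j$ upwards, and $S_j$ is bounded.
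\begin{lemmaenv}\label{moment} Let $\varepsilon=1/(6\beta M)$. Then $\E\mu_j^{1+\varepsilon}\leq3$ for every $j$.
\end{lemmaenv}
\proof Put $w_j=2-S_j/M$, a martingale with values in $[1,3]$. We claim that
\begin{equation}\label{super} \E_{j-1}\big((1+f_j)^{1+\varepsilon}w_j\big) \; \leq \; (1+4\delta)w_{j-1}. \end{equation}
Off $\Omega_j$ this is trivial. On $\Omega_j$ we have, by \eqref{orth},
\[ \E_{j-1}f_j^2\leq\beta^2V_j,\qquad \E_{j-1}(f_jS_j)\geq\beta V_j-2\delta M. \]
Since $\varepsilon\leq1$, Taylor's theorem gives $(1+f)^{1+\varepsilon}\leq1+(1+\varepsilon)f+2\varepsilon f^2$ for $|f|\leq1/2$. The left-hand side of \eqref{super} is therefore at most
\[ w_{j-1}-\frac{\beta V_j}{M}+4\delta+6\varepsilon\beta^2V_j \; = \; w_{j-1}+4\delta, \]
which proves the claim. Iterating, we get $\E(\mu_j^{1+\varepsilon}w_j)\leq2(1+4\delta)^k\leq3$.\endproof\\[11pt]
For the second step we need two classical inequalities. Rudin's inequality (\cite{Rudin}; see also \cite[Chapter 4]{TaoVu}) states that
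\begin{equation}\label{rudin} \Big\Vert\sum_{b\in D}c_be(b\theta)\Big\Vert_p \; \ll \; \sqrt p\,\Big(\sum_{b\in D}|c_b|^2\Big)^{1/2} \end{equation}
for dissociated $D\subseteq\mathbb Z$ and $p\geq2$. The Littlewood--Paley inequality states that if $g_i\in L^2(\mathbb R)\cap L^r(\mathbb R)$ are finitely many functions, with $\widehat{g_i}$ supported in $\{2^{i-1}\leq|\xi|\leq2^{i+2}\}$, then
\begin{equation}\label{LP} \Big\Vert\sum_ig_i\Big\Vert_r \; \ll \; r^{3/2}\Big\Vert\Big(\sum_i|g_i|^2\Big)^{1/2}\Big\Vert_r. \end{equation}
To obtain this dependence on $r$, restrict $i$ to a residue class modulo $4$. Mikhlin's multiplier theorem, whose constant is $O(r)$ \cite[Theorem 6.2.7]{Grafakos}, gives $\Vert\sum g_i\Vert_r\ll r\Vert\sum\pm g_i\Vert_r$ for all choices of signs. Khintchine's inequality then costs a further $O(\sqrt r)$.

We combine \eqref{rudin} with a decomposition into dissociated sets, a device familiar from work of Bourgain \cite{BourgainAP} and closely related to Chang's theorem \cite{Chang}.
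\begin{lemmaenv}\label{block} If $|c_b|\leq1$ and $p\geq2$, then $\Vert\sum_{b\in A_i}c_be(b\theta)\Vert_p\ll L\sqrt{pQ_i}$.
\end{lemmaenv}
\proof Repeatedly remove from $A_i$ a dissociated subset of largest possible size. Let $D_l$ be the $l$th set removed, and let $n_l$ be the number of elements present just before its removal. Then $|D_l|\geq n_l^2/Q_i$, so
\[ \sum_l|D_l|^{1/2} \; \leq \; \sqrt{Q_i}\sum_l\frac{|D_l|}{n_l} \; \leq \; \sqrt{Q_i}\,(1+L). \]
Now apply \eqref{rudin} to each $D_l$.\endproof
\begin{lemmaenv}\label{trunc} For every $j$ we have $\E\big(\mu_{j-1}|f_j-\beta T_j|\big)\leq n^{-18}$.
\end{lemmaenv}
\proof We may assume that $j$ is active. Write $T_j=\sum_iP_i(\theta_j)$, where $P_i$ is the sine polynomial formed from the frequencies in $B_j\cap A_i$. Fix $t_0,\dots,t_{j-1}$ and apply \eqref{LP} to the functions $g_i(x)=\kappa_j(x)P_i(\theta_{j-1}+x)$. The condition on the supports holds because all elements of $B_j$ are at least $nY_j$. As $t_j$ has density $\kappa_j^r$, the conclusion is that
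\[ \E_{j-1}|T_j|^r \; \leq \; (Cr^{3/2})^r\,\E_{j-1}Z^r,\qquad\mbox{where } Z=\Big(\sum_iP_i(\theta_j)^2\Big)^{1/2} \]
and $C$ is absolute. Let $p=r(1+1/\varepsilon)$, so that $p\ll L\beta M$. By H\"older's inequality and Lemma \ref{moment} we have $\E(\mu_{j-1}Z^r)\leq3\Vert Z\Vert_p^r$. Since $\theta_j$ is uniform modulo $1$, Minkowski's inequality and Lemma \ref{block} give $\Vert Z\Vert_p^2\ll L^2pQ(j)$. Using \eqref{active}, Proposition \ref{struct} and \eqref{params}, we obtain
\begin{equation}\label{key} \Big(\E\big(\mu_{j-1}|\beta T_j|^r\big)\Big)^{2/r} \; \ll \; \frac{L^6\beta^3MQ}{k} \; \ll \; \frac{L^{10}M^9}{n^5} \; = \; L^{-8}. \end{equation}
Now $|z_j|\leq|4\beta T_j|^r$, so $\E(\mu_{j-1}|z_j|)\leq e^{-r}\leq n^{-30}$. By Markov's inequality, the complement of $\Omega_j$ has weight at most $n^{-20}$ with respect to $\mu_{j-1}$. On that complement $|f_j-\beta T_j|\leq n$, while on $\Omega_j$ we have $f_j-\beta T_j=\E_{j-1}z_j-z_j$. The total is at most $n^{-19}+2n^{-30}$.\endproof\\[11pt]
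The next lemma takes the place of the exact factorisation in \cite{GR}. It is here that the smallness of the clusters is used.
\begin{lemmaenv}\label{fourier} Let $u_j(y)=\E\big(\mu_je(y\theta_j)\big)$. Then $|u_j(y)|\leq2\beta$ for all $j$ and all non-zero integers $y$.
\end{lemmaenv}
\proof We prove by induction the stronger bound $\beta+jn^{-18}$. Note that $u_j(0)=1$, that $u_0(y)=0$ for $y\neq0$, and that by symmetry we may take $y>0$. Write $v=\phi_ju_{j-1}$, which vanishes outside $(-Y_j,Y_j)$. By Lemma \ref{trunc}, $u_j(y)$ differs by at most $n^{-18}$ from
\begin{equation}\label{rec} v(y)+\frac{\beta}{2i}\sum_{b\in B_j}\psi_j(b)\big(v(y+b)-v(y-b)\big). \end{equation}
If $y<Y_j$ then only the term $v(y)$ survives, and the inductive hypothesis applies to it. If $y\geq Y_j$ then only the terms $v(y-b)$ with $|y-b|<Y_j$ survive. These $b$ lie in at most two $j$-clusters, so there are at most $2G$ of them, and at most one equals $y$. In this case \eqref{rec} has modulus at most $\frac\beta2(1+4\beta G)\leq\beta$.\endproof\\[11pt]
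We can now deduce Theorem \ref{mainthm}. Let $j$ be active. In \eqref{V}, a given $b$ interacts only with the at most $G$ elements $b'$ of its own cluster. So \eqref{psi}, Lemma \ref{fourier}, \eqref{params} and \eqref{size} give
\[ \E(\mu_{j-1}V_j) \; \geq \; \tfrac12|B_j|\big(\tfrac14-2\beta G\big) \; \geq \; \frac{N}{32}. \]
By \eqref{orth} and Lemma \ref{trunc}, it follows that
\[ \E(\mu_jS_j)-\E(\mu_{j-1}S_{j-1}) \; = \; \E(\mu_{j-1}f_jS_j) \; \geq \; \frac{\beta N}{32}-Mn^{-18}. \]
For inactive $j$ the left-hand side is zero. There are at least $k/2$ active indices, so on summing we find that
\[ \E\big(\mu_kS(\theta_k)\big) \; \geq \; \frac{\beta kN}{64}-o(1) \; \geq \; \frac{\beta n}{128}-o(1) \; = \; 2M-o(1). \]
This contradicts \eqref{upper}, and proves the theorem subject to Proposition \ref{struct}.\endproof\\[11pt]
\noindent\textbf{4. Proof of the structural estimate.} Here $M$ is any upper bound for $\Vert S\Vert_\infty$. We use a second product over separated scales. If a large part of $A_i$ is generated by a few elements, then by prescribing the phases of those elements we can make all the corresponding sines positive. The difficulty is to do this at many scales without disturbing the rest of $A$.

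Write $X_i=2^i$. For each non-empty $A_i$, choose $\Gamma_i$ attaining $Q_i$, and a dissociated set $D_i\subseteq\Gamma_i$ of size $\dim\Gamma_i$. By maximality, each element of $\Gamma_i$ is a combination of elements of $D_i$ with coefficients $0,\pm1$. Sort the indices $i$ according to the dyadic ranges of $|\Gamma_i|$ and $|D_i|$, and the residue of $i$ modulo $\lceil50\log_2n\rceil$. There are $O(L^3)$ classes. Fix one of them, $I$, and choose $h,d\geq1$ so that $h\leq|\Gamma_i|<2h$ and $d/2<|D_i|\leq d$ for $i\in I$. It suffices to prove that
\begin{equation}\label{goal} |I|\,h^2 \; \ll \; M^2dL. \end{equation}
Note that the numbers $X_i$, $i\in I$, are separated by factors of at least $n^{50}$.\\[11pt]
\emph{Selecting the scales.} Let $R=n^3$. For $H\subseteq I$, let $\Lambda(H)$ be the set of all sums $\sum_{i\in H}x_i$, where
\begin{equation}\label{xi} x_i=\sum_{\lambda\in D_i}r_\lambda\lambda,\qquad r_\lambda\in\mathbb Z,\quad|r_\lambda|\leq R. \end{equation}
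For any such numbers, and any $i\in I$, we have
\begin{equation}\label{small} |x_i|\leq2n^4X_i,\qquad\sum_{l<i}|x_l|\leq n^{-45}X_i. \end{equation}
Go through $I$ in decreasing order. On reaching $i$, let $\Lambda_i$ be $\Lambda(H)$, where $H$ is the set of indices selected so far (so initially $\Lambda_i=\{0\}$). Say that $i$ is \emph{blocked} if some $y\in\Lambda_i-\Lambda_i$ satisfies
\[ n^{-20}X_i\leq|y|\leq n^{20}X_i. \]
Say that $a\in A$ is a \emph{stray} for $i$ if $a>2n^{10}X_i$ and some $y\in\Lambda_i$ satisfies
\[ n^{-10}X_i\leq|a-y|\leq n^{10}X_i. \]
If $i$ is not blocked, we \emph{select} it when it has at most $h/100$ strays, and \emph{reject} it otherwise. From now on $H$ denotes the final set of selected indices, $m=|H|$, and $\Lambda=\Lambda(H)$. The largest index is always selected, so $m\geq1$.\\[11pt]
\emph{Many indices are selected.} Suppose that $\Lambda-\Lambda$ meets exactly $\sigma$ of the intervals $[2^l,2^{l+1})$. Taking an element from every other such interval, we get at least $\sigma/2$ numbers with distinct subset sums. These sums are combinations of at most $md\leq2n$ generators, with integer coefficients of size at most $2R\sigma$. Hence $2^{\sigma/2}\leq(4R\sigma+1)^{md}$, and so
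\[ \sigma \; \ll \; mdL. \]
At most $\sigma$ indices are blocked. Every stray lies within a factor of $2$ of an element of $\Lambda$, so by Lemma \ref{count}(i) only $O(\sigma M)$ elements of $A$ are ever strays.

Moreover, no $a$ is a stray for two rejected indices $i>i'$. For suppose that this is witnessed by $y\in\Lambda_i$ and $y'\in\Lambda_{i'}$. Since $i$ was not selected, \eqref{small} shows that $y'$ is within $n^{-45}X_i$ of some $y''\in\Lambda_i$. Then $|a-y''|\leq2n^{-40}X_i$, so that
\[ \tfrac12n^{-10}X_i\leq|y-y''|\leq2n^{10}X_i, \]
and $i$ would have been blocked. It follows that $O(\sigma M/h)$ indices are rejected. As $h\leq5M/2$, we conclude that
\begin{equation}\label{many} |I| \; \ll \; mdLM/h. \end{equation}

\noindent\emph{Each selected index contributes to $S$.} Let $K(x)=\sum_{|l|\leq R}(1-|l|/R)e(lx)$ be the Fej\'er kernel. Take independent exponential variables $\tau_i$ with means $1/(2\pi X_i)$, and put
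\[ W_0(\theta)=\prod_{i\in H}\prod_{\lambda\in D_i}K(\lambda\theta),\qquad W(\theta)=\E\prod_{i\in H}\prod_{\lambda\in D_i}K\big(\lambda(\theta-\tau_i)\big). \]
Both functions are non-negative. Write $\nu(a)=\int_0^1W_0(\theta)e(a\theta)\,d\theta$. This is the sum, over all representations $a=\sum_{i\in H}x_i$ of the form \eqref{xi}, of the weights $\prod_\lambda(1-|r_\lambda|/R)$. In particular $0\leq\nu(a)\leq\nu(0)$. By \eqref{chi}, the integral $\int_0^1W(\theta)e(a\theta)\,d\theta$ is the same sum with each weight multiplied by
\begin{equation}\label{phase} \prod_{i\in H}\chi_i(x_i),\qquad\mbox{where }\chi_i(x)=\frac1{1-ix/X_i}. \end{equation}
(In the denominator, the factor $i$ multiplying $x$ is $\sqrt{-1}$.) Since $|\chi_i|\leq1$, we have $\int_0^1W\leq\nu(0)$.

We first check that
\begin{equation}\label{nu} \nu(a)\geq\tfrac12\nu(0)\qquad\mbox{for }a\in\Gamma_i,\ i\in H. \end{equation}
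We have $K(x)|1-e(x)|^2\leq4/R$. Deleting a factor from $W_0$ does not increase its integral, as all Fourier coefficients are non-negative. So for each $\lambda\in D_i$, the norm of $1-e(\lambda\theta)$ in $L^2(W_0\,d\theta/\nu(0))$ is at most $2/\sqrt R$. By the triangle inequality, the norm of $1-e(a\theta)$ is at most $2n/\sqrt R\leq1$. This is \eqref{nu}.

Next, let $a\in A$ be an element which is not a stray for any selected index, and consider any representation of $a$. Fix $i\in H$ and put $y=\sum_{l>i}x_l\in\Lambda_i$. By \eqref{small} we have $|a-y|\leq3n^4X_i$. There are two cases.
\begin{itemize}
\item If $a>2n^{10}X_i$, then $|a-y|<n^{-10}X_i$, because $a$ is not a stray. Hence $|x_i|\leq2n^{-10}X_i$ and $\chi_i(x_i)=1+O(n^{-10})$.
\item If $a\leq2n^{10}X_i$, then $|y|<n^{-20}X_i$, because $i$ is not blocked. Hence $\chi_i(x_i)=\chi_i(a)+O(n^{-20})$. This is again $1+O(n^{-10})$ if $a<n^{-10}X_i$.
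\end{itemize}
At most one $i\in H$ satisfies $n^{-10}X_i\leq a\leq2n^{10}X_i$. So, up to an error $O(n^{-9})$, the product \eqref{phase} equals $\chi_i(a)$ if there is such an $i$, and equals $1$ otherwise. Its imaginary part is therefore at least $-O(n^{-9})$, and is at least $2/5-O(n^{-9})$ if $a\in\Gamma_i$ for some $i\in H$.

The selected indices have at most $mh/100$ strays between them, and each contributes at least $-\nu(0)$ to $\int_0^1SW$. Using \eqref{nu}, we arrive at
\[ M\nu(0) \; \geq \; \int_0^1SW \; \geq \; \nu(0)\Big(\frac15\cdot\frac{99mh}{100}-\frac{mh}{100}-O(n^{-8})\Big) \; \geq \; \frac{mh}{10}\,\nu(0). \]
Thus $m\leq10M/h$. Substituting this into \eqref{many} gives \eqref{goal}, and Proposition \ref{struct} follows.\endproof\\[11pt]
\noindent\textbf{5. Further remarks on the sine problem.} The exponent $5/9$ comes from three competing requirements. The total gain is of order $\beta n$, so $\beta$ must be about $M/n$. To keep the digits nearly independent we need $\beta G$ to be small, which limits their number to $k\ll n^2/M^3$. To keep the factors positive we need, by \eqref{key}, that $k$ exceed $\beta^3MQ$ by a power of $L$.\\[11pt]
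For special sets the last requirement is milder. If every $A_i$ is dissociated, for instance, then $Q=n$. The middle expression in \eqref{key} is then $O(L^6M^7/n^4)$, and the same proof gives $\Vert S\Vert_\infty\geq n^{4/7}L^{-2}$.\\[11pt]
It is natural to guess that Bourgain's exponent $2/3$ is correct. By Lemma \ref{count}(i), the sets $A_i$ have $O(M)$ elements each. If one could gain about $|A_i|^{1/2}$ from each of them simultaneously, the total would be $\gg n/\sqrt M$, and this would force $M\gg n^{2/3}$. We have not been able to do so. Our argument has to merge many dyadic scales into a single digit before the dependence on earlier digits becomes manageable, and this already rules out reaching $2/3$ by the present method.

\end{document}
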